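\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{stmaryrd}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pow}[1]{\llbracket#1\rrbracket}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Lucas congruences force modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

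\subjclass[2020]{11F03, 11F11, 11B65, 11J91}
\keywords{Ap\'ery-like numbers, Lucas congruences, Modular forms, Converse theorems}

\begin{abstract}
Let $t=q+\cdots$ and $Z=1+\cdots$ be integer $q$-series that are quotients of series with polynomially bounded coefficients, and expand $Z$ in powers of $t$. We prove that if the coefficients satisfy the Lucas congruences modulo enough primes, and no power of $Z$ is a rational function of $t$, then $t$ is a uniformizer of a congruence group of genus zero and $Z$ is a modular form for that group. No symmetry, recurrence or differential equation is assumed. This is a converse to a theorem of Beukers, Tsai and Ye.
\end{abstract}

\maketitle

\section{Introduction}

A sequence of integers $\{T(n)\}_{n\ge0}$ with $T(0)=1$ satisfies the \emph{Lucas congruences} modulo a prime $p$ when
\[
T(n)\equiv T(n_0)\cdots T(n_s)\pmod p
\]
for every $n$, where $n_0,\dots,n_s$ are the digits of $n$ in base $p$. For the generating function $F(t)=\sum_{n\ge0}T(n)t^n$, this means that
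\begin{equation}\label{lucas}
F(t)\equiv A_p(t)F(t^p)\pmod p
\end{equation}
for a polynomial $A_p$ of degree less than $p$. These congruences hold for the Ap\'ery numbers \cite{G}, for the sporadic Ap\'ery-like numbers \cite{MS}, and for large classes of constant term sequences and binomial sums \cite{SvS,ABD}.

The best known examples also have a modular parametrization. The Ap\'ery numbers $A(n)=\sum_{k}\binom nk^2\binom{n+k}k^2$, for instance, satisfy $\sum_{n\ge0}A(n)t^n=Z$ with
\[
t=\left(\frac{\eta(\tau)\eta(6\tau)}{\eta(2\tau)\eta(3\tau)}\right)^{12}\quad\text{and}\quad Z=\frac{\eta(2\tau)^7\eta(3\tau)^7}{\eta(\tau)^5\eta(6\tau)^5},
\]
both of which are integer power series in $q=\exp(2\pi i\tau)$. Beukers, Tsai and Ye \cite{BTY} showed that such a parametrization explains the congruences. They take a genus zero group that is $\Gamma_0(N)$ or one of its Atkin--Lehner extensions, a uniformizer (Hauptmodul) $t$, and a form $Z$ of weight $2$ with multiplier of order at most $2$ that vanishes only at the pole of $t$, to order at most $1$. If the $q$-expansions are integral, then the coefficients of $Z$ in powers of $t$ satisfy the Lucas congruences modulo every prime.

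A central question about Ap\'ery-like numbers runs the other way: do their arithmetic properties force a modular origin? Zagier \cite{Z} conjectured that they do for a family of three-term recurrences. The closest known characterizations of modular $q$-series start from some symmetry. Cummins and Gannon \cite{CG} assume that the series satisfies modular equations, and Calegari, Dimitrov and Tang \cite{CDT} assume that it is modular for a subgroup of finite index in $\SL_2(\Z)$. We show that the Lucas congruences can replace all such assumptions.

Call a power series in $q$ \emph{tempered} if it is a quotient of two power series whose complex coefficients have polynomial growth. Call a set $\mathcal S$ of primes \emph{large} if
\[
\#\{p\in\mathcal S:p\le x\}/\sqrt x\longrightarrow\infty\qquad(x\to\infty).
\]
Every set of positive density is large.

\begin{theorem}\label{main1}
Let $t\in q+q^2\Z\pow q$ and $Z\in1+q\Z\pow q$ be tempered, and define $\{T(n)\}$ by
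\[
\sum_{n=0}^\infty T(n)t^n=Z.
\]
Suppose that $\{T(n)\}$ satisfies the Lucas congruences modulo every prime in a large set. Put $q=\exp(2\pi i\tau)$. Then one of the following holds.
\begin{enumerate}
\item Some positive power of $Z$ is a rational function of $t$.
\item There is a discrete group $\Gamma\subset\PSL_2(\R)$ of genus zero, containing a principal congruence subgroup $\Gamma(N)$, such that $t$ is a uniformizer of $X(\Gamma)$ and $Z$ is a meromorphic modular form for $\Gamma$ of positive integer weight, with a multiplier of finite order.
\end{enumerate}
\end{theorem}

\begin{remark}
A meromorphic modular form is a quotient of holomorphic ones, so temperedness is necessary for (2). By a theorem of Thompson \cite{Th}, only finitely many groups $\Gamma$ can occur, up to conjugacy. Theorem~\ref{main1} does not settle Zagier's conjecture, which assumes a recurrence but no parametrization by the unit disc.
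\end{remark}

Much of the conclusion survives if $t$ has arbitrary complex coefficients. Andr\'e's algebraicity criterion \cite[Th\'eor\`eme 5.4.3]{An2} states that a series $f\in\Z\pow t$ is algebraic if, for some $t=q+\cdots$, both $t$ and $f(t)$ are meromorphic in a disc $|q|<\rho$ with $\rho>1$. Modular forms show that this fails for $\rho=1$; see \cite[\S1.1]{CDT}. The next theorem says that, among series with the Lucas property, every tempered example on this boundary comes from a Fuchsian group.

\begin{theorem}\label{main2}
Let $F(t)=\sum_{n\ge0}T(n)t^n\in1+t\Z\pow t$, where $\{T(n)\}$ satisfies the Lucas congruences modulo every prime in a large set, and assume that no positive power of $F$ is rational. Suppose that $t\in q+q^2\CC\pow q$ is such that $t$ and $F(t)$ are tempered. Then the following hold.
\begin{enumerate}
\item The series $F$ satisfies a linear differential equation over $\Q(t)$. Its minimal operator $L$ is Fuchsian, of order $k+1$ with $k\ge1$.
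\item As a function of $\tau$ in the upper half-plane $\HH$, the series $t$ is a uniformizer for a Fuchsian group $\Gamma$ of finite covolume and genus zero, where either
\[
q=\exp(2\pi i\tau)\qquad\text{or}\qquad q=\left(\frac{\tau-i}{\tau+i}\right)^e\ \text{ for some integer }e\ge1.
\]
\item The projective monodromy group of $L$ is the image of $\Gamma$ under the $k$-th symmetric power of a faithful representation $\Gamma\to\PGL_2(\CC)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proofs of both theorems use only \eqref{lucas} with $\deg A_p=O(p)$.
\end{remark}

As an application, Calabi--Yau periods with the Lucas property, a conifold point and a differential equation of order at least $4$ have no tempered parametrization, modular or not.

\begin{corollary}\label{cor}
Let $\{T(n)\}$ satisfy the Lucas congruences modulo every prime in a large set. Suppose that $F$ has a minimal differential operator of order at least $4$, with a monodromy matrix $g$ such that $g-1$ has rank one. Then there is no $t\in q+q^2\CC\pow q$ for which $t$ and $F(t)$ are both tempered. This applies to $T(n)=(5n)!/n!^5$, and to $T(n)=\binom{2n}n^s$ for every $s\ge4$.
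\end{corollary}

For $s\le3$ such a parametrization of $\sum\binom{2n}n^st^n$ exists, by rational functions when $s=1$ and by Jacobi's theta functions when $s=2,3$.

The proofs construct auxiliary functions, in the manner of Andr\'e \cite{An1}. The idea of deriving a differential equation from congruences modulo many primes, and the form of the box principle in Lemma~\ref{dependence}, go back to Perelli and Zannier \cite{PZ}. Lemma~\ref{second} is in the spirit of the proof of the Mahler--Manin conjecture \cite{BDGP} and of Bost's arithmetic Lefschetz theorems \cite{Bo}. Lemma~\ref{twist} ends with the resultant argument of Gelfond's transcendence criterion.

\section{Proof of Theorem~\ref{main2}}\label{sec2}

Throughout this section, $t\in q+q^2\CC\pow q$ and $Z=F(t)$ are tempered, $F\in 1+t\Z\pow t$, and \eqref{lucas} holds with $\deg A_p=O(p)$ for all $p$ in a large set $\mathcal S$. We regard a power series in $t$ also as a power series in $q$; its order and leading coefficient are the same in both variables. A prime denotes $d/dt$. We put
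\[
u_j=F^{(j)}/F\in\Z\pow t,\qquad u=u_1.
\]
Tempered series form a ring that is stable under $d/dq$ and under inversion of series with nonzero constant term. In particular, each $u_j$ is tempered.

Let $\D$ be the open unit disc. For an integer $m\ge1$, let $\mathcal B_m$ be the set of holomorphic functions $h$ on $\D$ with
\[
|h(q)|\le\left(\frac m{1-|q|}\right)^m.
\]
Every series with coefficients of polynomial growth lies in some $\mathcal B_m$. We have $\mathcal B_m\mathcal B_l\subset\mathcal B_{m+l}$. The sum of two elements of $\mathcal B_m$, and the product of one with a constant of modulus at most $m$, lie in $\mathcal B_{m+1}$. Cauchy's estimate on a circle of radius $(1-|q|)/(m+1)$ shows that $d/dq$ maps $\mathcal B_m$ into $\mathcal B_{m+1}$.

We call a sequence $\mathcal F_m$ $(m\ge2)$ of finite indexed families of power series \emph{admissible} if $\#\mathcal F_m\le m^{O(1)}$ and there are holomorphic functions $b_m$ on $\D$ with $b_m(0)=1$ and $b_m\mathcal F_m\subset\mathcal B_{O(m)}$. Two kinds will occur.
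\begin{itemize}
\item The monomials of degree at most $m$ in each of finitely many tempered series. Here $b_m$ is a power of a common denominator $b$, normalized by $b(0)=1$.
\item The series $t^iu_j$ with $0\le i,j\le m$. Let $b$ be a common denominator of $t$, $u$ and $(dt/dq)^{-1}$. The recursion $u_{j+1}=(dt/dq)^{-1}du_j/dq+uu_j$ and the rules above give $b^{2j}u_j\in\mathcal B_{O(j)}$, so one may take $b_m=b^{3m}$.
\end{itemize}

Before proving Theorem~\ref{main2} we establish five lemmas. Constants never depend on $m$ or $p$.

\begin{lemma}\label{leading}
Let $\mathcal F_m$ be admissible, and let $h=aq^n+\cdots$, with $a\ne0$, be a linear combination of $\mathcal F_m$ with coefficients of modulus at most $H$. Then
\[
\log|a|\le\log H+O(m\log(m+n)).
\]
If $h$ vanishes to order at least $\nu\ge0$ at a fixed point $z\in\D\setminus\{0\}$, then one may subtract $c_z\nu$ from the right-hand side, where $c_z>0$.
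\end{lemma}

\begin{proof}
The holomorphic function $b_mh$ has leading term $aq^n$. The first bound is Cauchy's estimate on $|q|=1-1/(2n+2)$. For the second, put $\rho=1-(1-|z|)/(2n+2)$. Jensen's inequality gives
\[
|a|\le\rho^{-n}(|z|/\rho)^\nu\max_{|q|=\rho}|b_mh|,
\]
where $\rho^{-n}$ is bounded and $|z|/\rho\le2|z|/(1+|z|)<1$.
\end{proof}

\begin{lemma}\label{dependence}
Let $\mathcal F_m$ be admissible, with members in $\Z\pow t$, and suppose that $\#\mathcal F_m\ge m^2D_m$, where $1\le D_m\le m$. Suppose that there is a constant $c$ such that, for each $p\in\mathcal S$, the reduction modulo $p$ of any integer combination of $\mathcal F_m$ is either zero or of order at most $c(m+D_mp)$. Then $\mathcal F_m$ is linearly dependent over $\Q$ for all large $m$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal F_m$ is independent, and put $J=\#\mathcal F_m$. Consider the $(H+1)^J$ combinations with integer coefficients in $[0,H]$. If two of them agree modulo $t^n$, where $n\le J$, then by Lemma~\ref{leading} their coefficients of $t^n$ differ by at most $Hm^{c_1m}$, for a constant $c_1$. Hence the combinations have at most $(2Hm^{c_1m})^{J/2}$ different truncations modulo $t^{\lfloor J/2\rfloor}$. For $H=\lceil2m^{c_1m}\rceil$, two truncations coincide. Subtracting, we obtain a combination $at^n+\cdots$ with
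\[
a\in\Z\setminus\{0\},\qquad n\ge m^2D_m/3,\qquad\log|a|\ll m\log n.
\]

Put $x=n/(2cD_m)$, so that $m\ll\sqrt x$ and $n\ll x^{3/2}$. If $m$ is large and $p\in\mathcal S$ is at most $x$, then $c(m+D_mp)<n$, and so $p$ divides $a$. Therefore
\[
\sum_{p\in\mathcal S,\ p\le x}\log p\ll\sqrt x\log x.
\]
If the sum has $r$ terms, it is at least $\log r!$. Since $\mathcal S$ is large, this is impossible for large $m$.
\end{proof}

By the \emph{degree} of an element of a function field we mean the degree of its polar divisor.

\begin{lemma}\label{three}
Let $f,g\in\Z\pow t$ be tempered. Suppose that for all large $p\in\mathcal S$ their reductions lie in a field $K_p\subset\F_p(\!(t)\!)$ of bounded degree over $\F_p(t)$, and have degree $O(p)$ in $K_p$. Then $t,f,g$ are algebraically dependent over $\Q$.
\end{lemma}

\begin{proof}
Modulo $p$, a combination of the monomials $t^if^jg^l$ with $0\le i,j,l\le m$ has degree $O(mp)$. So it is zero or has order $O(mp)$. Discard the small primes from $\mathcal S$ and apply Lemma~\ref{dependence} with $D_m=m$.
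\end{proof}

The following is a weak form of a known multiplicity estimate; see \cite{BB}.

\begin{lemma}\label{mult}
Let $y$ be holomorphic near $t=0$ and satisfy a Fuchsian linear differential equation over $\CC(t)$. If $P$ is a complex polynomial of degree at most $m$ and $h=P(t,y,y')\ne0$, then $\ord h\le m^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\Sigma$ consist of $0$, $\infty$ and the singularities of the equation. The analytic continuations of $h$ span a space of dimension $r\le m^{O(1)}$. Let $W$ be the Wronskian of a basis containing $h$. At a point of $\Sigma$ with local coordinate $x$, every element of the space is $O(|x|^{-cm})$ in sectors. Since monodromy multiplies $W$ by constants, $dW/W$ is a rational differential with simple poles. Its residues are nonnegative outside $\Sigma$. Their real parts are at least $-O(mr+r^2)$ on $\Sigma$, and at least $\ord h-O(mr+r^2)$ at $0$. The residues add up to zero, which gives the bound.
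\end{proof}

Call $z\in\D$ an \emph{algebraic point} if near $z$ we can write
\[
t=\frac{f_1(x)}{f_0(x)},\qquad u=\frac{g_1(x)}{g_0(x)}.
\]
Here $x$ is a nonconstant holomorphic function vanishing at $z$, and $f_0,f_1,g_0,g_1$ are convergent power series over a number field whose coefficients satisfy linear recurrences with polynomial coefficients.

\begin{lemma}\label{second}
Suppose that $F$ satisfies a Fuchsian linear differential equation and that $u$ is transcendental over $\Q(t)$. Then $0$ is the only algebraic point of $\D$.
\end{lemma}

\begin{proof}
Let $z\ne0$ be an algebraic point. Multiply the four series by a common integer so that their constant terms are algebraic integers. The recurrences give positive integers $1=d_0\mid d_1\mid d_2\mid\cdots$ such that $d_n$ is a denominator for the coefficients of $x^n$. They also show that $d_n$ and all conjugates of these coefficients are $\exp(O(n\log n))$ as $n\to\infty$.

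Put $\nu=\lfloor m^{4/3}\rfloor$. If $n_1\ge\dots\ge n_{2m}\ge0$ have sum less than $\nu$, then $n_i\le\nu/i$. So $\prod_{i\le2m}d_{\lfloor\nu/i\rfloor}$ is a common denominator for the first $\nu$ coefficients of any product of $2m$ of the four series. This denominator, and the conjugates of these coefficients, are $\exp(O(\nu\log^2m))$. For $P\in\Z[X,Y]$ of degree at most $m$ in each variable, the condition
\[
(f_0g_0)^mP(f_1/f_0,\,g_1/g_0)=O(x^\nu)
\]
therefore amounts to $O(\nu)$ linear equations with integer coefficients of that size, in $(m+1)^2$ unknowns. By Siegel's lemma there is a solution $P\ne0$ whose height $H$ satisfies
\[
\log H\ll\nu^2m^{-2}\log^2m\ll m.
\]

The series $P(t,u)=at^n+\cdots$ is nonzero and lies in $\Z\pow t$. Lemma~\ref{mult}, applied to $F^mP(t,u)$, gives $n\le m^{O(1)}$. At $z$, the function $P(t,u)$ vanishes to order at least $\nu-O(m)$. So Lemma~\ref{leading} gives
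\[
0\le\log|a|\le O(m\log m)-c_zm^{4/3},
\]
which is false for large $m$.
\end{proof}

We shall use standard Picard--Vessiot theory \cite{PS}. We also use the theorem of Chudnovsky and Katz (see \cite{An1,DGS}): if a convergent series in $\Z\pow t$ satisfies a linear differential equation over $\Q(t)$, then its minimal operator is Fuchsian with rational exponents.

\begin{proof}[Proof of Theorem~\ref{main2}]
\emph{Step 1: the differential equation.} Modulo $p\in\mathcal S$, the series $F(t^p)$ has derivative zero, so \eqref{lucas} gives
\begin{equation}\label{uj}
u_j\equiv A_p^{(j)}/A_p\pmod p\qquad(j\ge0).
\end{equation}
A combination of the $t^iu_j$ with $0\le i,j\le m$ thus reduces to a polynomial of degree $O(m+p)$ divided by $A_p$. By Lemma~\ref{dependence} with $D_m=1$, these series are linearly dependent for large $m$. This is a linear differential equation for $F$.

The minimal operator $L$ is Fuchsian with rational exponents. Since $F$ has rational coefficients, $L$ is minimal over $\CC(t)$ as well. If $L$ had order $1$, a power of $F$ would be rational. This proves (1), and shows that $u\notin\Q(t)$.

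\smallskip
\emph{Step 2: the orbit of $F$ is a curve.} Let $E=\Q(t,u,u',u'',\dots)$. We claim that $\Q(t)$ is algebraically closed in $E$. Let $\alpha\in E$ be algebraic over $\Q(t)$, and let $P\in\Z[t,X]$ be irreducible with $P(t,\alpha)=0$. Since $\alpha\in\Q(\!(t)\!)$, the polynomial $P$ is absolutely irreducible, so it stays irreducible modulo all large primes. By \eqref{uj}, $\alpha$ reduces to an element of $\F_p(t)$ for all large $p\in\mathcal S$. Hence $\deg_XP=1$, as claimed.

In particular, $u$ is transcendental over $\Q(t)$. On the other hand, $t,u,u'$ are algebraically dependent by \eqref{uj} and Lemma~\ref{three}. Thus $E/\Q(t)$ is a regular extension of transcendence degree $1$. The same holds for $\CC E/\CC(t)$, because $E$ and $\CC$ are linearly disjoint over $\Q$.

Let $\Sigma$ consist of $0$, $\infty$ and the singularities of $L$, and put $U=\PP^1(\CC)\setminus\Sigma$. Let $V$ be the space of solutions of $L$ at a base point of $U$ close to $0$, and let $G\subset\mathrm{GL}(V)$ be the differential Galois group. The subgroup fixing $\CC E$ is the stabilizer of the line $[F]\in\PP(V)$. By the Galois correspondence, the orbit
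\[
\mathcal C=G\cdot[F]
\]
has dimension $1$ and is a single orbit of the identity component $G^\circ$. So $\mathcal C$ is an irreducible curve. It spans $\PP(V)$, since $L$ is minimal. It follows that
\begin{equation}\label{fixed}
\text{a nontrivial element of $\PGL(V)$ fixes only finitely many points of $\mathcal C$.}
\end{equation}

\smallskip
\emph{Step 3: the disc is the whole Riemann surface of $u$.} Let $M\subset\PGL(V)$ be the projective monodromy group, let $M_F$ be the stabilizer of $[F]$, and let $\widetilde U\to U$ be the Galois covering with group $M$. The continuations of $u$ over $U$ are the germs $y'/y$ with $[y]\in M\cdot[F]$, so they are parametrized by $\widetilde U/M_F$. Let $\mathcal R$ be obtained from $\widetilde U/M_F$ by filling in every puncture at which the map to $U$ has finite local degree.

The functions $t$ and $u$ are meromorphic on $\mathcal R$, because $L$ is Fuchsian. The series $u\in\Z\pow t$ defines a point $o\in\mathcal R$ at which $t$ is a local coordinate. The surface $\mathcal R$ is not compact, as $u$ is transcendental. Since $u$ is single-valued on $\D$, the map $t$ lifts to $\widetilde U/M_F$ away from $t^{-1}(\Sigma)$. A small loop around a point of $t^{-1}(\Sigma)$ lifts to a closed loop, which therefore surrounds a filled puncture. We obtain a holomorphic map
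\[
\varphi:\D\longrightarrow\mathcal R,\qquad\varphi(0)=o.
\]

Let $\psi:\{|z|<\rho\}\to\mathcal R$ be the universal covering, where $\rho\le\infty$, normalized by $\psi(0)=o$ and $t(\psi(z))=z+\cdots$. Andr\'e's criterion, applied to $u$, gives $\rho\le1$. By the Schwarz lemma, $\rho=1$ and $\varphi=\psi$. Near every point of $\varphi^{-1}(o)$ we have $u=F'(t)/F(t)$, so each such point is algebraic. By Lemma~\ref{second}, the fibre is $\{0\}$. Hence $\varphi$ is an isomorphism, and we identify $\mathcal R$ with $\D$.

\smallskip
\emph{Step 4: the Fuchsian group.} Let $z\in\mathcal R$ lie over $s\in\Sigma$, with local degree $e$. It corresponds to a line $[y]\in M\cdot[F]$ fixed by $g^e$, where $g\in M$ is a local monodromy at $s$. We claim that $z$ is an algebraic point if $g^e\ne1$.

Use the local coordinate $x=(t-s)^{1/e}$, or $x=t^{-1/e}$ if $s=\infty$. We may write
\[
y=x^\alpha\sum_{n\ge0}y_nx^n,\qquad\alpha\in\Q,\quad y_0=1.
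\]
Let $\sigma\in\operatorname{Aut}(\CC/\overline\Q)$ act on coefficients. Then $y^\sigma$ is a formal solution of $L$ at a regular singular point, so it converges, and $[y^\sigma]$ is fixed by $g^e$. Analytic continuation gives a differential $\CC(t)$-embedding $\iota:\CC E\to\CC(\!(x)\!)$ with $\iota(u)=y'/y$. Since $\sigma$ fixes $u$, the map $\sigma\iota\sigma^{-1}$ is another such embedding, and it sends $u$ to $(y^\sigma)'/y^\sigma$. Its image lies in the Picard--Vessiot field of $L$, so it extends to an element of $G$. Therefore $[y^\sigma]\in\mathcal C$.

By \eqref{fixed}, there are only finitely many series $y^\sigma$, so all the $y_n$ are algebraic. The equation $Ly=0$ gives a linear recurrence for them with coefficients in $\overline\Q[n]$, so they lie in a number field. Up to a rational multiple of a power of $x$, we have
\[
u=\sum_{n\ge0}(n+\alpha)y_nx^n\Big/\sum_{n\ge0}y_nx^n.
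\]
This proves the claim. By Lemma~\ref{second}, we conclude that $g^e=1$ whenever $z\ne0$.

Now let $\mathcal H$ be obtained from $\widetilde U$ by filling in the punctures over those $s\in\Sigma$ whose local monodromy has finite order in $M$. By what we have just proved, the natural map $\mathcal H\to\mathcal R=\D$ is a connected unramified covering over $\D\setminus\{0\}$. If its degree is infinite, then $\mathcal H=\HH$ with $q=\exp(2\pi i\tau)$. If its degree $e$ is finite, then $\mathcal H$ is a disc with coordinate $q^{1/e}$, which we write as $(\tau-i)/(\tau+i)$.

In both cases $M$ acts on $\mathcal H=\HH$ faithfully and properly discontinuously, that is, as a Fuchsian group $\Gamma$. The function $t$ identifies $\HH/\Gamma$ with the complement of a finite set in $\PP^1(\CC)$, and there are finitely many branch values. So $\Gamma$ has finite covolume and genus zero. This proves (2).

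By \eqref{fixed}, the image $\overline G$ of $G$ in $\PGL(V)$ acts faithfully on $\mathcal C$. As a homogeneous curve under a linear algebraic group, $\mathcal C$ is rational, so $\overline G$ is an algebraic subgroup of $\PGL_2$. It contains $M\cong\Gamma$, which is not virtually solvable. Hence $\overline G=\PGL_2$. Lift its action on $\PP(V)$ to an action of $\SL_2$ on $V$. Then $F$ is a highest weight vector that generates $V$, so $V\cong\Sym^k\CC^2$. This proves (3).
\end{proof}

\section{Proofs of Theorem~\ref{main1} and Corollary~\ref{cor}}

We keep the notation of Section~\ref{sec2}. The \emph{commensurator} of a Fuchsian group $\Gamma$ is the group of $g\in\PSL_2(\R)$ such that $g\Gamma g^{-1}$ is commensurable with $\Gamma$. We need three known results.

\begin{itemize}
\item[(A)] (Casale--Freitag--Nagloo \cite[Theorem 1.1]{CFN}.) Let $t$ be a uniformizer of a Fuchsian group of finite covolume and genus zero. Then $t$, $dt/d\tau$ and $d^2t/d\tau^2$ are algebraically independent over $\CC(\tau)$. If $g\in\PSL_2(\R)$ and $t(g\tau)$ is algebraic over the field they generate over $\CC(\tau)$, then $g$ lies in the commensurator.
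\item[(B)] (Margulis \cite{Ma}; see also \cite{MR}.) A Fuchsian group of finite covolume with non-discrete commensurator is arithmetic. For an arithmetic group, the squared traces of the elements of the commensurator lie in a single number field. An arithmetic group with a cusp is conjugate to a group commensurable with $\PSL_2(\Z)$, whose commensurator is $\PGL_2^+(\Q)$.
\item[(C)] (Calegari--Dimitrov--Tang \cite[Theorem 1.0.1]{CDT}.) A modular form of integer weight for a subgroup of finite index in $\SL_2(\Z)$, holomorphic on $\HH$, meromorphic at the cusps and with expansion in $\Z\pow q$, is modular for a congruence subgroup.
\end{itemize}

The integrality of $t$ enters through the next lemma.

\begin{lemma}\label{twist}
Let $t\in q+q^2\Z\pow q$ be tempered and as in Theorem~\ref{main2}(2). Put $\theta=q\,d/dq$ and $Y=\theta t$. If $\zeta$ is a root of unity of prime order $\ell$, then $\tilde t=t(\zeta q)$ is algebraic over $\CC(t,Y,Y')$.
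\end{lemma}

\begin{proof}
The series $Y$ and $Y'=dY/dt$ are tempered and lie in $\Z\pow q=\Z\pow t$. Let $\xi=\tau$ in the first case of Theorem~\ref{main2}(2), and $\xi=q^{1/e}$ in the second. The functions $y_1=(dt/d\xi)^{1/2}$ and $y_2=\xi y_1$ solve the uniformizing equation $y''+Q(t)y=0$ of $\Gamma$, which is Fuchsian with $Q\in\CC(t)$. Now $Y$ is a constant multiple of $y_1^2$ or of $y_1y_2$. So $Y$ satisfies a Fuchsian equation, and $2YY''-Y'^2+4QY^2$ is a constant $\kappa$. Hence
\begin{equation}\label{system}
\theta t=Y,\qquad\theta Y=YY',\qquad\theta Y'=\tfrac12\left(Y'^2-4Q(t)Y^2+\kappa\right).
\end{equation}
By (A), $R=\CC[t,Y,Y']$ is a polynomial ring in three variables.

Put $\mu=\lfloor m^{6/5}\rfloor$. The operators $\binom\theta i$ preserve $\Z\pow q$, and the binomial theorem gives
\[
\tilde t^{\,l}\equiv\sum_{i<\mu}(\zeta-1)^i\binom\theta i(t^l)\pmod{(\zeta-1)^\mu}.
\]
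Let $\Lambda\subset\Z\pow q$ be the additive group generated by the series $f\cdot\binom\theta i(t^l)$, where $i<\mu$, $l\le m$, and $f$ is a monomial of degree at most $m$ in each of $t,Y,Y'$. Let $\delta(t)$ be the denominator of $Q$. By \eqref{system}, the elements of $\delta^\mu\Lambda$ lie in $R$ and have degree $O(\mu)$. So $\Lambda$ has rank $O(\mu^3)$.

Consider the polynomials $P$ in four variables, of degree at most $m$ in each, with integer coefficients in $[0,2^m]$. There are at least $2^{m^5}$ of them. Modulo $(\zeta-1)^\mu$, the series $P(t,Y,Y',\tilde t)$ lie in the image of $\Lambda\otimes\Z[\zeta]$, which has at most $\ell^{O(\mu^4)}$ elements. Since $\mu^4=o(m^5)$, for every large $m$ there is an integer polynomial $P_m\ne0$, of height at most $2^m$ and degree at most $m$ in each variable, with
\[
P_m(t,Y,Y',\tilde t)\equiv0\pmod{(\zeta-1)^\mu}.
\]

Suppose that $\tilde t$ is transcendental over $R$. Then this series has a leading term $aq^n$, and the norm of $a$ is a nonzero multiple of $\ell^\mu$. Lemma~\ref{leading} applies to every conjugate of the series, and gives $\mu\ll m\log(m+n)$. So $n\ge\exp(cm^{1/5})$ for some $c>0$ and all large $m$. Viewed in $R[X]$, the polynomial $P_m$ has at most $4m$ irreducible factors. One of them, say $Q_m$, satisfies
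\begin{equation}\label{huge}
\ord Q_m(\tilde t)\ge\exp(cm^{1/5})/4m.
\end{equation}
By Lemma~\ref{mult}, $Q_m\notin R$ for large $m$. The resultant of $Q_m$ and $Q_{m+1}$ with respect to $X$ is an element of $R$ of degree $O(m^2)$. It lies in the ideal they generate, so its order is at least the smaller of the orders of $Q_m(\tilde t)$ and $Q_{m+1}(\tilde t)$. By Lemma~\ref{mult} again, it vanishes for all large $m$. Thus $Q_m$ is eventually independent of $m$, up to a constant factor, and \eqref{huge} gives $Q_m(\tilde t)=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Assume that (1) fails. Then Theorem~\ref{main2} applies and provides a group $\Gamma$. It is the group of all elements of $\PSL_2(\R)$ that preserve $t$.

\smallskip
\emph{Step 1: $\Gamma$ is a congruence group.} For a prime $\ell$, let $g_\ell$ be the translation by $1/\ell$ in the first case of Theorem~\ref{main2}(2), and the rotation about $i$ through $2\pi/(e\ell)$ in the second. It multiplies $q$ by $\exp(2\pi i/\ell)$. By Lemma~\ref{twist} and (A), it lies in the commensurator of $\Gamma$. As $g_\ell\to1$, the group $\Gamma$ is arithmetic by (B). In the second case the squared traces $2+2\cos(2\pi/(e\ell))$ have unbounded degree, contrary to (B). So $q=\exp(2\pi i\tau)$, and $\infty$ is a cusp of $\Gamma$.

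Choose $\beta\in\PSL_2(\R)$ such that $\beta\Gamma\beta^{-1}$ is commensurable with $\PSL_2(\Z)$. The point $\beta\infty$ is a rational cusp, so we may assume that $\beta\tau=a\tau+b$. The translation by $a$ lies in $\beta\Gamma\beta^{-1}$, so $a\in\Q$, and we may take $a=1$. Since $t$ has real coefficients, the reflection $\tau\mapsto-\bar\tau$ normalizes $\Gamma$. It also normalizes $\PSL_2(\Z)$ and conjugates $\beta$ to $\beta^{-1}$. Hence $\beta^2$ commensurates $\PSL_2(\Z)$, which gives $b\in\Q$. So $\Gamma$ itself is commensurable with $\PSL_2(\Z)$.

It follows that $t$ is algebraic over $\CC(j)$, and hence over $\Q(j)$. Choose a nonzero $P\in\Z[X]$ such that $P(j)t$ is integral over $\Z[j]$. Then (C) applies to $\eta^{24\deg P}P(j)t$. Thus $t$ is invariant under some $\Gamma(N)$, and $\Gamma(N)\subset\Gamma$.

\smallskip
\emph{Step 2: comparison with Eisenstein series.} Let $E_2,E_4,\dots$ be the normalized Eisenstein series of level one, and put
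\[
v=E_2E_4/E_6\in\Z\pow q.
\]
This series is tempered and transcendental over $\CC(j)$. For $p\ge5$ we have $E_{p-1}\equiv1$ and $E_{p+1}\equiv E_2\pmod p$ (see \cite{SD}), so that
\[
v\equiv\frac{E_{p+1}E_4}{E_{p-1}E_6}\pmod p.
\]
The right-hand side is a quotient of two forms of weight $p+5$, so it reduces to a rational function of $j$ of degree $O(p)$. Reducing the algebraic relation between $t$ and $j$ shows that $K_p=\F_p(t,j)$ has bounded degree over both $\F_p(t)$ and $\F_p(j)$. By \eqref{uj} and Lemma~\ref{three}, $t,u,v$ are algebraically dependent. Hence $u$ is algebraic over $\CC(t,v)$.

Put $y=E_4^{1/4}$. As functions of $j$, the pair $y,\tau y$ spans the solutions of a hypergeometric equation whose Galois group has identity component $\SL_2$. Ramanujan's identities give $y^{-1}dy/dj=(1-v)/(12j)$. Let $\mathcal N$ be the Picard--Vessiot field generated over $\CC(t,j)$ by $V$, $y$, $\tau y$ and their derivatives, and let $K$ be the algebraic closure of $\CC(t)$ in $\mathcal N$. The Galois group $\mathcal G$ of $\mathcal N/K$ is connected, and it maps onto both $G^\circ$ and $\SL_2$.

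The subgroup $B$ fixing $K(v)$ is the stabilizer of the line $[y]$. It is parabolic, hence connected. Since $u$ is algebraic over $K(v)$, the group $B$ fixes $u$, and so it fixes $[F]$. The kernel of $\mathcal G\to\SL_2$ is normal and lies in $B$. It therefore fixes every point of $\mathcal C=\mathcal G\cdot[F]$, and acts trivially on $\PP(V)$ by \eqref{fixed}.

The resulting action of $\SL_2$ on $\PP(V)$ lifts to $V$. The Wronskian of $L$ is algebraic, so $\mathcal G$ acts on $V$ with determinant $1$. As $\mathcal G$ is connected, it acts on $V$ through this lift. Now $F$ is a highest weight vector that generates $V$, and $\dim V=k+1$. So $B$ acts on $F$ and on $y^k$ by the same character. We conclude that
\[
w=Z^4/E_4^k=(F/y^k)^4\in K(v).
\]

\smallskip
\emph{Step 3: $Z$ is modular.} The series $w\in1+q\Z\pow q$ is algebraic over $\CC(t,v)$, and hence over $\Q(t,v)$. So for large $p$ its reduction has bounded degree over $K_p$. For $p\in\mathcal S$, the congruence \eqref{lucas} reads $Z^{1-p}\equiv A_p(t)$, and therefore
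\[
w^{1-p}\equiv A_p(t)^4\left(E_4^{p-1}/E_{p-1}^4\right)^k\pmod p.
\]
The right-hand side has degree $O(p)$ in $K_p(w)$. Thus $w$, like $t$, has bounded degree in this field. So there is a fixed finite set of monomials in $t$ and $w$ that is linearly dependent modulo infinitely many primes, and hence over $\Q$. This shows that $w$ is algebraic over $\Q(t)$, and that $F/y^k\in K$.

It follows that $\mathcal C$ consists of the lines $[(a+b\tau)^kZ]$ with $(a:b)\in\PP^1(\CC)$. Let $\gamma\in\Gamma$ be represented by a matrix in $\SL_2(\R)$ with lower row $(c,d)$. The function $Z(\gamma\tau)$ is an analytic continuation of $F$, so its line lies on $\mathcal C$. Thus
\[
Z(\gamma\tau)=(a+b\tau)^kZ(\tau)
\]
for some $a,b\in\CC$. Since $E_4/(\theta t)^2$ is a modular function, $W=Z^2/(\theta t)^k$ is algebraic over $\CC(t)$, and $W(\gamma\tau)$ is one of its finitely many conjugates. Hence
\[
\frac{W(\gamma\tau)}{W(\tau)}=\left(\frac{a+b\tau}{c\tau+d}\right)^{2k}
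\]
is algebraic over $\CC(t)$. But $t$ is periodic, so $\tau$ is transcendental over $\CC(t)$, and the quotient is constant. It takes only finitely many values as $\gamma$ varies. Therefore
\[
Z(\gamma\tau)=\chi(\gamma)(c\tau+d)^kZ(\tau)
\]
with a multiplier $\chi$ of finite order. Finally, $Z$ is meromorphic at the cusps because $W$ is algebraic. This proves (2).
\end{proof}

It remains to deduce the corollary.

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that $t$ exists. No positive power of $F$ is rational, since the minimal operator has order $k+1\ge4$. By Theorem~\ref{main2}(3), $g$ is a scalar multiple of $\Sym^k\gamma$ for some $\gamma\in\SL_2(\CC)$. As $g-1$ has rank one, $g$ is not scalar and has an eigenspace of dimension $k$. If $\gamma$ is not diagonalizable, then $g$ has a single Jordan block, which is impossible. Otherwise the eigenvalues of $g$ form a geometric progression with ratio different from $1$. Each then has multiplicity at most $\lceil(k+1)/2\rceil<k$, which is again impossible.

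The sequences $(5n)!/n!^5$ and $\binom{2n}n^s$ satisfy the Lucas congruences modulo every prime, by Lucas' theorem for multinomial coefficients. Their generating functions satisfy irreducible hypergeometric equations of orders $4$ and $s$. At the finite nonzero singularity, the local monodromy $g$ is such that $g-1$ has rank one \cite{BH}.
\end{proof}

\end{document}
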